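\documentclass{amsart}
\usepackage{amssymb,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assm}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\tr}{tr}
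\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}

\title[The Grothendieck--Katz conjecture for periodic pencils]{The Grothendieck--Katz conjecture for periodic pencils of flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A pencil of flat connections $d-\sum s_jB_j$ is periodic if integer shifts of $s$ preserve it up to gauge equivalence. Examples are the KZ, Casimir and Dunkl connections, and equivariant quantum connections of symplectic resolutions with rational shift operators. We prove the Grothendieck--Katz $p$-curvature conjecture, at all rational parameters, for every logarithmic periodic pencil on an open subset of projective space. We also prove that the semisimplified monodromy is integral and underlies a variation of Hodge structure. No integral formula for the solutions is assumed. The key is a rigidity theorem: an irreducible periodic pencil on a punctured line is the Mellin transform of a cohomologically rigid local system on a surface.
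\end{abstract}

\maketitle

\section{Background and Results}

\subsection{A brief overview of context}
Equivariant mirror symmetry predicts that the quantum connection of a conical symplectic resolution is a Gauss--Manin connection; see \cite{BMO11, MO19} for the program. For $T^*\PP^1$ the flat sections satisfy
\begin{equation}\label{eqn:TP1}
q\partial_q I=-\mu\left(\begin{pmatrix}0&0\\1&0\end{pmatrix}+\frac{q}{1-q}\begin{pmatrix}1&1\\1&1\end{pmatrix}\right)I,
\end{equation}
where $\mu$ is a ratio of equivariant parameters. Lee \cite{Lee23a} studied this equation modulo $p$. He built a flat endomorphism out of quantum Steenrod operations, and found that it kills Varchenko's polynomial solutions. He then conjectured that, for every resolution, this endomorphism is the \emph{$p$-curvature} \cite{Lee23b}. The $p$-curvature vanishes exactly when there is a full set of solutions modulo $p$.

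What do the solutions modulo $p$ tell us about the complex solutions? The central prediction is the Grothendieck--Katz conjecture: if the $p$-curvature of a connection vanishes for almost all $p$, then its monodromy is finite, so that all its solutions are algebraic. Katz proved this for Gauss--Manin connections \cite{Kat72}. His proof uses the integral lattice, the Hodge structure and the Frobenius on the cohomology of the family. To apply it to a quantum connection, one would first need a mirror family.

We show that these three structures can be obtained without a mirror. They are forced by the existence of shift operators.

\subsection{Periodic pencils}
Let $X\subseteq\PP^m$ be a nonempty affine open subset defined over $\Qb\subset\C$. A \emph{logarithmic pencil} on $X$ is a family of connections
\begin{equation}\label{eqn:pencil}
\nabla(s)=d-\sum_{j=1}^n s_j\sum_k B_{jk}\,d\log g_k,\qquad B_{jk}\in \mathrm{Mat}_N(\Qb),\quad g_k\in\Qb[X]^\times,
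\end{equation}
which is flat for all $s\in\C^n$. Let $\rho_s:\pi_1(X)\to\GL_N(\C)$ be its monodromy, and put $\tau_j=e^{2\pi i s_j}$.

\begin{defn}\label{defn:periodic}
A logarithmic pencil is \emph{periodic} if, for every $\gamma\in\pi_1(X)$, the function $f(\gamma)=\tr\rho_s(\gamma)$ is invariant under translation of $s$ by $\Z^n$.
\end{defn}

The notion is due to Etingof and Varchenko \cite{EV24a}. They ask for \emph{shift operators}, that is, gauge transformations rational in $s$ which carry $\nabla(s)$ to its integer translates. Their condition implies ours. They verify it for KZ, Casimir and Dunkl connections.

\subsection{Main Results}

\begin{thm}[Section \ref{ssec:GK}]\label{thm:GK}
Let $\nabla$ be a periodic pencil and $s\in\Q^n$. If the $p$-curvature of $\nabla(s)$ vanishes modulo almost all primes, then $\rho_s$ has finite image.
\end{thm}

The proof rests on a description of the monodromy which holds regardless of the $p$-curvature.

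\begin{thm}[Sections \ref{ssec:hodge} and \ref{ssec:motivic}]\label{thm:structure}
Let $\nabla$ be a periodic pencil.
\begin{enumerate}[label=(\roman*)]
\item Every trace $f(\gamma)$ is a Laurent polynomial in $\tau_1,\dots,\tau_n$ whose coefficients are algebraic integers.
\item For $s\in\Q^n$, every irreducible constituent of $\rho_s$ is defined over the algebraic integers. It underlies a polarizable complex variation of Hodge structure, and so do all its Galois conjugates.
\item For $\sigma\in\Gal(\Qb/\Q)$, let $\nabla^\sigma$ be obtained by applying $\sigma$ to the matrices $B_{jk}$ only. Then $\nabla^\sigma$ is periodic, and its traces $f^\sigma(\gamma)$ are obtained by applying $\sigma$ to the coefficients of $f(\gamma)$.
\end{enumerate}
\end{thm}

For instance, if the $B_{jk}$ are rational, then all traces lie in $\Z[\tau_1^{\pm1},\dots,\tau_n^{\pm1}]$.

Both theorems reduce to pencils with one parameter on a punctured line whose residues generate the matrix algebra. When $N\ge2$ we call these \emph{simple}. Their monodromy need not be rigid, but rigidity appears once we add a variable. Let $y$ be the coordinate on $\Gm$, and let $L_\tau$ be the local system of flat sections of $d+s\,dy/y$, where $\tau=e^{2\pi is}$.

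\begin{thm}[Section \ref{ssec:rigid}]\label{thm:rigid}
Let $\nabla$ be a simple periodic pencil on $X$. After multiplying the residues by $N$ and shrinking $X$, there are an open subset $j:U\hookrightarrow X\times\Gm$ and an irreducible local system $\cL$ on $U$ such that
\[
\rho_s\cong R^1(\mathrm{pr}_X)_*(j_*\cL\otimes L_\tau)\quad\text{for generic } s.
\]
Moreover, $\cL$ can be chosen cohomologically rigid, with finite determinant and quasi-unipotent monodromy at infinity.
\end{thm}

In Section \ref{sec:quantum} we apply Theorems \ref{thm:GK} and \ref{thm:structure} to every conical symplectic resolution whose quantum connection is logarithmic and whose shift operators are rational. This hypothesis is expected always to hold, and we do not prove it. Nor do we prove that periodic pencils are of geometric origin. By Theorem \ref{thm:rigid}, for simple pencils and generic rational $s$ this would follow from Simpson's conjecture on rigid local systems.

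\subsection{Related work}
The closest earlier work is that of Etingof and Varchenko. For periodic pencils with regular singularities, they show that the monodromy is defined over the field of algebraic functions of the $\tau_j$, with complex coefficients \cite{EV24a}. They also compute the spectrum of the $p$-curvature, which is nilpotent at rational parameters \cite{EV24b}. Lee's conjecture has been studied for Springer resolutions \cite{Lee23b}, for Calabi--Yau threefolds \cite{BLP26}, and through Fukaya categories \cite{Rez26}. We do not use it.

Besides Gauss--Manin connections, the Grothendieck--Katz conjecture is known for rigid local systems on a punctured line \cite{Kat96}, and for connections whose differential Galois group has solvable identity component \cite{And04, Bos01}. Esnault and Groechenig proved that rigid connections on projective varieties with vanishing $p$-curvature are unitary \cite{EG20}.

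Parts of Theorem \ref{thm:structure} are known for particular families, through explicit descriptions. Examples are the hypergeometric integrals for KZ \cite{SV91}, the Hecke algebra monodromy for Springer resolutions \cite{BMO11}, and the theorem of Bezrukavnikov and Okounkov on Nakajima varieties announced in \cite[Theorem 5]{Oko18}. Here periodicity is the only input.

\subsection{Methods}
The shift operator turns the pencil into a $\cD$-module on $X\times\Gm$, as in the theory of the Mellin transform \cite{LS91, GL96}. This gives a local system $\cL$ on a surface. The Galois group acts on such local systems, so it takes the monodromy family to other families which are again \emph{algebraic} in $\tau$.

An algebraic family can be examined in two places. At $\tau=1$ the monodromy is trivial, and the Taylor expansion sees only integral powers of a Frobenius eigenvalue. At a general root of unity the monodromy is irreducible, and its deformations are constrained by purity. The two sets of weights are incompatible. We use this once to show that the family is Galois invariant, and once more to show that $\cL$ is rigid.

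Several tools are borrowed. Frobenius weights on the unipotent completion were used to study representations near the trivial one by Litt \cite{Lit18}. The production of quasi-unipotent points follows Esnault and Kerz \cite{EK23}. The final passage from $p$-curvature to unitarity is modelled on \cite{Kat72, EG20}.

\subsection{Organization of the paper}
Section \ref{sec:pencils} reduces to simple pencils. Section \ref{sec:mellin} constructs $\cL$, and Section \ref{sec:galois} proves Galois invariance. Section \ref{sec:rigidity} proves rigidity. Section \ref{sec:frobenius} constructs the Frobenius structure and proves Theorem \ref{thm:GK}. Section \ref{sec:quantum} returns to quantum connections.

\section{Periodic pencils}\label{sec:pencils}
In this section we make the elementary reductions and recall some facts about traces.

\subsection{Reduction to simple pencils}
Gronwall's inequality gives
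\begin{equation}\label{eqn:gronwall}
\|\rho_s(\gamma)^{\pm1}\|\le e^{C_\gamma|s|}.
\end{equation}
An entire periodic function with this growth is a Laurent polynomial in the $\tau_j$. So each $f(\gamma)$ is a Laurent polynomial, as observed in \cite{EV24a}.

On a punctured line $X=\mathbb{A}^1\setminus\{x_1,\dots,x_r\}$, a pencil with one parameter has the form
\begin{equation}\label{eqn:simple}
\nabla(s)=d-s\sum_i B_i\,\frac{dx}{x-x_i}.
\end{equation}
Put $\Gamma=\pi_1(X)$ and $u=2\pi is=\log\tau$. For the standard generators $\gamma_i$ we have
\begin{equation}\label{eqn:leading}
\rho_s(\gamma_i)=1+uB_i+O(u^2).
\end{equation}
If the $B_i$ generate $\mathrm{Mat}_N(\C)$, it follows that $\rho_s$ is irreducible for small $s\ne0$, hence for all $s$ outside a discrete set.

\begin{lem}\label{lem:reduction}
It suffices to prove Theorems \ref{thm:GK} and \ref{thm:structure} for simple pencils. In doing so we may multiply the $B_i$ by a positive integer and remove points from $X$.
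\end{lem}

\begin{proof}
We first restrict to a general line in $\PP^m$ defined over $\Qb$. This is surjective on fundamental groups, and the new residues are integer combinations of the $B_{jk}$. So only two points need comment. First, $\nabla^\sigma$ is flat, since the linear relations among the forms $d\log g_k\wedge d\log g_l$ are defined over $\Q$. Second, the Hodge property can be tested on the line. Indeed, periodicity forces the eigenvalues of all residues to be integral linear forms in $s$, so $\rho_s$ is quasi-unipotent at infinity for rational $s$. A semisimple local system with this property underlies a polarizable complex variation exactly when it is fixed by rescaling the Higgs field, and this rescaling commutes with restriction \cite[\S4]{Sim92}, \cite[\S10.1]{Moc06}. The same argument allows us to remove points.

Next we restrict $s$ to a line through an integer vector. These lines contain all rational points, and they are dense, so they suffice for Theorem \ref{thm:GK} and for parts (ii) and (iii). Part (i) follows from (ii). Indeed, by Fourier inversion over the $M$-torsion points for large $M$, each coefficient of $f(\gamma)$ becomes an algebraic integer after multiplication by $M^n$, and we may use two coprime values of $M$.

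Now let $\nabla^{(a)}$ be the pencils given by the composition factors of $\C^N$ under the $B_i$. For generic $s$ they are the irreducible constituents of $\nabla(s)$, so the shift $s\mapsto s+1$ permutes their monodromy representations. Some permutation occurs for uncountably many $s$, and then it holds for the traces at all $s$. Hence each $\nabla^{(a)}$ becomes periodic after its residues are multiplied by a positive integer. A periodic pencil of rank one has integer residues, and both theorems are clear for it.

Theorem \ref{thm:structure} concerns only the semisimplification. Vanishing of $p$-curvature passes to subquotients. Once the semisimplification has finite monodromy, the differential Galois group has unipotent identity component, and Theorem \ref{thm:GK} follows from the solvable case \cite{And04, Bos01}.
\end{proof}

From here until Section \ref{sec:quantum}, $\nabla$ is a simple periodic pencil \eqref{eqn:simple}.

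\subsection{Pseudocharacters}
We use the following standard facts about pseudocharacters of degree $N$ of the finitely generated group $\Gamma$, with values in rings where $N!$ is invertible \cite[\S\S2--3]{Che14}.
\begin{enumerate}[label=(P\arabic*)]
\item There is a finite set $S\subset\Gamma$ such that the value at any $\gamma$ is a universal polynomial over $\Z[1/N!]$ in the values on $S$.
\item A pseudocharacter over an Artin local ring which is residually that of the trivial representation vanishes on a power of the augmentation ideal. If the ring is finite of residue characteristic $\ell$, it therefore factors through a finite $\ell$-group.
\item First order deformations of the trace of an absolutely irreducible representation $\cV$ are classified by $H^1(\Gamma,\End\cV)$.
\end{enumerate}

\section{Periodic pencils as Mellin transforms}\label{sec:mellin}
The aim of this section is to construct $\cL$, and to see how far it is determined by the pencil.

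\subsection{Mellin traces}
Let $\Delta\subset X\times\Gm$ be a closed curve, finite and \'etale over $X$. Let $j:U\hookrightarrow X\times\Gm$ be its complement. Fix a base point $x_0\in X(\Qb)$, and denote fibers over it by a subscript $0$.

\begin{defn}
The \emph{Mellin trace} of a local system $\cL$ on $U$ is
\[
m_\cL(\gamma)(\tau)=\sum_i(-1)^{i+1}\tr\big(\gamma\mid H^i(\Gm,j_*\cL_0\otimes L_\tau)\big),\qquad\gamma\in\Gamma .
\]
\end{defn}

For all but finitely many $\tau$, only $H^1$ is nonzero. The definition also makes sense for deformations of $\cL$ over $\C[\epsilon]/\epsilon^2$ whose local monodromy along $\Delta$ is undeformed.

\begin{lem}\label{lem:degree}
There are integers $d(\gamma)$, depending only on $U$ and $\gamma$, such that $m_\cL(\gamma)$ is a Laurent polynomial with exponents in $[-d(\gamma),d(\gamma)]$. Its coefficients are constructible functions of $\cL$. They lie in a valuation ring $\cO$ whenever $\cL$ has a lattice over $\cO$.
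\end{lem}

\begin{proof}
The fiber $U_0$ is homotopy equivalent to a wedge of circles. A lift of $\gamma$ to $\pi_1(U)$ acts on its cellular cochains by matrices of Fox derivatives. These have entries in $\Z[\pi_1(U)]$ and do not depend on $\cL$. Each element of $\pi_1(U)$ acts on $L_\tau$ by a power of $\tau$. This proves the claims for the trace on $H^*(U_0,\cL\otimes L_\tau)$. The correction is the trace on $H^0(\Delta_0,R^1j_*\cL\otimes L_\tau)$. It is a sum, over the points of $\Delta_0$ fixed by $\gamma$, of a fixed power of $\tau$ times a trace on the local coinvariants of $\cL$.
\end{proof}

\subsection{Construction of the local system}

\begin{prop}\label{prop:mellin}
After multiplying the $B_i$ by $N$ and shrinking $X$, there are a curve $\Delta$ defined over $\Qb$ and an irreducible local system $\cL$ on $U$ with $m_\cL=f$.
\end{prop}

\begin{proof}
\emph{Step 1: the shift operator.} For generic $s$ the representations $\rho_s$ and $\rho_{s+1}$ are irreducible with equal traces. By the Riemann--Hilbert correspondence, the regular connections $\nabla(s)$ and $\nabla(s+1)$ are isomorphic on $X$. For infinitely many $s$ the isomorphism has pole orders below a fixed bound, and so solves a fixed finite linear system with coefficients in $\Qb[s]$. Hence there is
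\[
A(s,x)\in\GL_N(\Qb(s)\otimes\Qb[X]),\qquad \nabla(s+1)A(s)=A(s)\nabla(s).
\]
Multiplying the $B_i$ by $N$ replaces $A$ by a product of $N$ translates. The degree of $\det A$ in $s$ then becomes divisible by $N$. We multiply $A$ by a power of $s$ so that this degree is zero.

\emph{Step 2: its growth.} Fix a generic $s$, and put $G_n=A(s+n-1,x_0)\cdots A(s,x_0)$. Then $G_n\rho_s(\gamma)G_n^{-1}=\rho_{s+n}(\gamma)$. Finitely many of the $\rho_s(\gamma)$ span $\mathrm{Mat}_N(\C)$. By \eqref{eqn:gronwall}, conjugation by $G_n$ therefore has norm $e^{O(n)}$; that is, $\|G_n\|\,\|G_n^{-1}\|\le e^{O(n)}$. Since $|\det G_n|=e^{O(n)}$, we get $\|G_n^{\pm1}\|\le e^{O(n)}$.

By the Perron--Kreuser theorem, a slope $\nu$ of the Newton polygon at $s=\infty$ of a recurrence with rational coefficients gives a solution $v_n$ with $0<\limsup(\|v_n\|/n!^\nu)^{1/n}<\infty$. So the only slope of $A(s,x_0)$ is zero. The same holds at a general point of $X$.

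\emph{Step 3: the $\cD$-module.} On $\C(s)\otimes\C[X]^N$ define $(Te)(s)=A(s)^{-1}e(s+1)$. This operator commutes with $\nabla$, and $Ts=(s+1)T$. Letting $y$ act by $T$ and $y\partial_y$ by $-s$ makes
\[
\cM=\sum_{k\in\Z}T^k\,\C[X][s]^N
\]
a $\cD$-module on $X\times\Gm$.

It is holonomic, by Bernstein's criterion. Indeed, let $b(s)$ be a common denominator of $A^{\pm1}$. The elements obtained from constant vectors by at most $n$ operations have the common denominator $\prod_{|k|\le n}b(s+k)$, and degrees and pole orders $O(n)$ in $s$ and $x$. So they span a space of dimension $O(n^2)$.

Shrink $X$ so that $\cM$ is smooth away from a curve $\Delta$ as above. Since $A$ is defined over $\Qb$, so is $\Delta$. By Step 2, each element of $\cM$ is killed by an operator $\sum_{k=0}^tc_k(s)T^k$, with $c_k\in\C(X)[s]$ and $\deg c_0=\deg c_t=\max_k\deg c_k$. This is Fuchs' condition at $y=0$ and $y=\infty$. Hence $\cM$ is regular along these two divisors. It may be irregular along $\Delta$, which will not matter.

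\emph{Step 4: the perverse sheaf.} For $s_0$ outside a countable set, the direct image of $\cM\otimes y^{s_0}$ to $X$ is $\cM/(s-s_0)\cM=\nabla(s_0)$. The de Rham functor commutes with proper direct images of all holonomic modules. It commutes with extension across $y=0,\infty$ by regularity there. So the perverse sheaf $\mathcal P=\mathrm{DR}(\cM)$ satisfies
\[
R(\mathrm{pr}_X)_*(\mathcal P\otimes L_\tau)\cong\rho_s[1]\quad\text{for generic } s .
\]
For generic $\tau$, this functor sends each simple constituent of $\mathcal P$ to a local system in degree $-1$. As $\rho_s$ is irreducible, exactly one constituent contributes.

Suppose that this constituent is supported on a component of $\Delta$. Setting $\tau=1$ in the traces, we find that the direct image of an irreducible local system along a connected finite covering of $X$ has trivial semisimplification. Then the local system and the covering are both trivial, and $N=1$, which is excluded. So the constituent is $j_*\cL[2]$ with $\cL$ irreducible, and $m_\cL=f$.
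\end{proof}

\subsection{Uniqueness}
The shift operator is unique only up to a scalar function of $s$. The next lemma says that the local monodromy at $y=0$ and $y=\infty$ essentially removes this freedom.

\begin{lem}\label{lem:faithful}
Let $\cL$ be irreducible, with $m_\cL=f$.
\begin{enumerate}[label=(\roman*)]
\item Only finitely many irreducible $\cL'$ on $U$ have $m_{\cL'}=f$ and the same local eigenvalues as $\cL$ along $y=0$ and $y=\infty$.
\item Let $\widetilde\cL$ be a deformation of $\cL$ over $\C[\epsilon]/\epsilon^2$ which is trivial on the local monodromy along $\Delta$, $y=0$ and $y=\infty$. If $m_{\widetilde\cL}=f$, then $\widetilde\cL$ is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
We work over $\mathsf k=\C(X)$. Let $\cM$ now be the simple regular holonomic module attached to $j_*\cL$. Put $s=-y\partial_y$ and $E=\C(s)\otimes_{\C[s]}\cM$. This is a vector space over $\mathsf k(s)$, with a connection in $x$ and a commuting shift operator $T=y$. Its specialization at a generic $s$ has monodromy $\rho_s$. So $E$ is irreducible as a connection, with endomorphisms $\C(s)$. Being simple, $\cM$ embeds in $E$. Any two nonzero $\cD$-submodules of $E$ span it over $\C(s)$, and so meet. Hence $\cM$ is the only simple submodule of $E$.

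Let $R_0,R_\infty$ be the residues at $y=0,\infty$ of a logarithmic extension of the connection underlying $\cL$. We use the determinant formula of \cite{LS91}:
\begin{equation}\label{eqn:det}
\det T=c\,\frac{h(s+1)}{h(s)}\left(\frac{\det(s+R_0)}{\det(s-R_\infty)}\right)^{\pm1},\qquad c\in\mathsf k^\times,\ h\in\mathsf k(s)^\times ,
\end{equation}
where the sign is universal. We recall the proof, since it applies unchanged to $\widetilde\cL$. The twisted cohomology of the fiber of $U$ is computed by a logarithmic de Rham complex on $\PP^1$, whose determinant line does not depend on $s$. Multiplication by $y$ identifies the complex for $s+1$ with the complex for $s$, with the lattice twisted by the divisor $\pm([0]-[\infty])$. Changing the lattice back contributes the two residue determinants. Finally, $E$ differs from the cohomology of the fiber by terms supported on $\Delta$, on which $T$ does not depend on $s$.

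(i) Let $E'$ be attached to $\cL'$. As in Step 1 above, $E'\cong E$ as connections. So $T'=r(s)T$ with $r\in\C(s)^\times$. By \eqref{eqn:det}, the divisor of $r^N$ has zero image in the free abelian group on $\C/\Z$. The same then holds for $r$, so $r=c\,h(s+1)/h(s)$ with $c\in\C^\times$ and $h\in\C(s)^\times$. Rescaling the isomorphism by $h$, we get $T'=cT$. Passing to the simple submodules, we see that $\cL'$ is generically the translate of $\cL$ by $c$. The local monodromy of $\cL$ is nontrivial along some component of $\Delta$, since otherwise $m_\cL=0$. The translate of this component must lie in $\Delta$, which leaves finitely many $c$.

(ii) The intermediate extension $\widetilde\cM$ attached to $\widetilde\cL$ is an extension of $\cM$ by itself, because the local monodromy along $\Delta$ is undeformed. Let $\widetilde E$ be its localization. By (P3), it is a trivial deformation of the connection $E$ at generic $s$. As in Step 1, it is then trivial over $\C(s)$. So $\widetilde T=(1+\epsilon r(s))T$ with $r\in\C(s)$.

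The residues $R_0,R_\infty$ are undeformed. Hence \eqref{eqn:det} gives $Nr=c_1+h_1(s+1)-h_1(s)$. After specializing $x$ we may take $c_1\in\C$ and $h_1\in\C(s)$. Then $r=b(s+1)-b(s)$ with $b=(c_1s+h_1)/N$, and rescaling by $1+\epsilon b$ removes $r$. So $\widetilde E$ splits. A complement to $\epsilon\widetilde E$ meets $\widetilde\cM$ in a nonzero submodule, which maps isomorphically to the simple module $\cM$. Thus $\widetilde\cM$ splits, and $\widetilde\cL$ is trivial.
\end{proof}

\section{Galois invariance of the monodromy}\label{sec:galois}
Let $\cL$ be any local system on $U$ with $m_\cL=f$. In this section we show that $f$ is Galois invariant, although $\cL$ need not be.

\subsection{The Galois action}
Fix a smooth compactification $\overline U$ of $U$ with strict normal crossing boundary. Let $K$ be a number field over which $\overline U$, its boundary components, the maps to $X$ and $\Gm$, the punctures $x_i$ and the base point are defined. Write $G_K=\Gal(\Qb/K)$.

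The local system $\cL$ is defined over a finitely generated ring. So for every large prime $\ell$ there is an isomorphism $\C\cong\Ql$ under which $\cL$ has a lattice over the integers $\cO$ of a finite extension of $\Q_\ell$. Fix such an $\ell$ and such an isomorphism, with $\ell$ unramified in $K$ and
\begin{equation}\label{eqn:ell}
\ell>N,\qquad \ell-1>2\max_{\gamma\in S}d(\gamma).
\end{equation}
Then $\cL$ is an \'etale local system, and it has Galois conjugates ${}^g\cL$ for $g\in G_K$.

Let $c:G_K\to\Z_\ell^\times$ be the inverse of the cyclotomic character. For $\tau$ in the open unit disc about $1$, the local system $L_\tau$ is \'etale, and ${}^gL_\tau=L_{\tau^{c(g)}}$. The Mellin trace extends to a continuous function from the profinite completion of $\Gamma$ to $\cO[\![\tau-1]\!]$. On such functions we define
\[
(g\cdot h)(\gamma)(\tau)=h(g^{-1}\gamma)\big(\tau^{1/c(g)}\big).
\]
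Direct images commute with Galois conjugation, so
\begin{equation}\label{eqn:equivariance}
g\cdot m_\cL=m_{{}^g\cL}.
\end{equation}

Let $\Fr\in G_K$ be a geometric Frobenius element at a prime of good reduction not above $\ell$, and let $Q=c(\Fr)$ be the size of the residue field. Let $J$ be the augmentation ideal of $\Ql[\Gamma]$, and let $\cA$ be the $J$-adic completion. Since $X$ has genus zero, $\Fr$ acts on $J^n/J^{n+1}$ by $Q^{-n}$. So $\cA$ is the completed free algebra on eigenvectors $e_i\equiv\gamma_i-1\bmod J^2$.

Call a continuous linear map $h:\cA\to\Ql[\![u]\!]$ a \emph{formal family}. By \eqref{eqn:leading}, $f$ is one. For a word $w$ of length $|w|$ in the $e_i$,
\begin{equation}\label{eqn:tate}
(\Fr\cdot h)(w)(u)=Q^{|w|}\,h(w)(u/Q).
\end{equation}
In particular, every eigenvalue of $\Fr$ on formal families is an integral power of $Q$.

\subsection{Purity}
We use the following consequences of the work of Deligne, Gabber and Lafforgue. Let $Y$ be $X$ or $U$. Let $\cV$ be an irreducible $\Ql$-local system on $Y_{\Qb}$ which is fixed by $\Fr^t$, and whose monodromy group has pro-order prime to $Q$. It specializes to the fiber over the residue field, where $\End\cV$ is pure of weight zero (\cite[VII.6--7]{Laf02}, \cite{Del12}). Hence:
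\begin{enumerate}[label=(W\arabic*)]
\item The eigenvalues of $\Fr^t$ on $H^1(Y,\End\cV)$ have absolute value at least $Q^{t/2}$ \cite[3.3.5]{Del80}.
\item Let $W\subseteq H^1(Y,\End\cV)$ be the subspace of classes which vanish on the local monodromy group of every boundary component. This is the first intersection cohomology of the compactification \cite[\S2]{EG18}. The eigenvalues of $\Fr^t$ on $W$ have absolute value exactly $Q^{t/2}$ \cite{BBD82}.
\end{enumerate}

\subsection{Invariance}

\begin{thm}\label{thm:invariant}
We have $g\cdot f=f$ for all $g\in G_K$.
\end{thm}

\begin{proof}
The stabilizer of $f$ is closed. By Chebotarev's theorem, the elements $\Fr$ for which $Q$ is a primitive root modulo $\ell$ generate a dense subgroup of $G_K$. So it suffices to treat one of these.

\emph{Step 1: interpolating the orbit.} Expand the monodromy at $s=0$, to get $\rho:\cA\to\mathrm{Mat}_N(\Ql[\![u]\!])$ with $\rho(e_i)=uB_i+O(u^2)$. Define a new representation by
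\[
\rho^z(e_i)(u)=z^{-1}\rho(e_i)(zu)\in \mathrm{Mat}_N\big(\Ql[z][\![u]\!]\big),
\]
and write its trace as $f_z=\sum_{k\ge0}z^kf^{(k)}$. By \eqref{eqn:tate},
\begin{equation}\label{eqn:flow}
f_1=f,\qquad \Fr\cdot f_z=f_{z/Q},\qquad \Fr\cdot f^{(k)}=Q^{-k}f^{(k)} .
\end{equation}
We must show that $f^{(k)}=0$ for all $k\ge1$.

\emph{Step 2: the interpolation is algebraic.} Fix $\gamma\in\Gamma$ and put $d=d(\gamma)$. By \eqref{eqn:equivariance} and \eqref{eqn:flow}, $f_z$ is a Mellin trace for $z=1,Q^{-1},Q^{-2},\dots$. For these $z$, Lemma \ref{lem:degree} puts $f_z(\gamma)$ in the span of the series $e^{au}$ with $|a|\le d$. This span is defined by linear equations which express every Taylor coefficient through the first $2d+1$. The coefficient of $u^n$ in $f_z(\gamma)$ is a polynomial in $z$ of degree at most $n$. So the equations hold identically in $z$, and
\[
f_z(\gamma)\in\Ql[z][\tau^{\pm1}],\qquad\deg_zf_z(\gamma)\le2d .
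\]

\emph{Step 3: it is integral.} At $z=Q^{-a}$ the coefficients of $f_z(\gamma)$ lie in $\cO$, by Lemma \ref{lem:degree}. For $\gamma\in S$, the nodes $Q^{-a}$ with $0\le a\le 2d$ are distinct modulo $\ell$, by \eqref{eqn:ell}. Lagrange interpolation gives $f_z(\gamma)\in\cO[z][\tau^{\pm1}]$. By (P1), this holds for all $\gamma$.

Thus $f_z$ is a pseudocharacter with values in $R=\cO[\![z,\tau-1]\!]$, and it is trivial at $\tau=1$. By (P2) it extends continuously to the pro-$\ell$ completion of $\Gamma$. By density of $\Gamma$, this extension agrees in $\Ql[\![z,u]\!]$ with the one given by $\cA$. So \eqref{eqn:flow} is an identity of $R$-valued functions. We may therefore evaluate it at any root of unity $\tau=\zeta$ of $\ell$-power order.

\emph{Step 4: weights.} Suppose that $k\ge1$ is minimal with $f^{(k)}\neq0$. The family $f^{(0)}$ is the trace of $e_i\mapsto uB_i$, so it is generically irreducible. Both $f^{(0)}$ and $f^{(k)}$ take values in Laurent polynomials. Hence we can choose $\zeta$ so that $f^{(0)}(\zeta)$ is the trace of an irreducible $\cV$ and $f^{(k)}(\zeta)\neq0$. Choose $t$ with $\zeta^{Q^t}=\zeta$.

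By \eqref{eqn:flow}, $\cV$ is fixed by $\Fr^t$. Its monodromy group is pro-$\ell$. Reducing $f_z$ modulo $z^{k+1}$ shows that $f^{(k)}(\zeta)$ is a first order deformation of its trace. By (P3), this is a nonzero class in $H^1(X,\End\cV)$. By \eqref{eqn:flow}, $\Fr^t$ multiplies the class by $Q^{-kt}$. This contradicts (W1).
\end{proof}

\section{Rigidity}\label{sec:rigidity}
We now transfer the Galois invariance from $f$ to a suitable choice of $\cL$, and compare weights a second time. In this section $\Fr$ is always chosen with $Q$ prime to the order of the residual monodromy group of $\cL$.

\subsection{Proof of Theorem \ref{thm:rigid}}\label{ssec:rigid}

\begin{lem}\label{lem:qu}
There is an irreducible $\cL$ with $m_\cL=f$ whose local monodromy along every boundary component of $\overline U$ is quasi-unipotent.
\end{lem}

\begin{proof}
Start with $\cL$ from Proposition \ref{prop:mellin}. List the eigenvalues of all its local monodromies as a point $\lambda$ of a torus. Let $\mathcal Z$ be the set of such lists for all irreducible $\cL'$ of the same rank with $m_{\cL'}=f$. It is constructible, by Lemma \ref{lem:degree}. By Theorem \ref{thm:invariant} and \eqref{eqn:equivariance}, it contains the lists $\lambda^{Q^a}$ of the conjugates of $\cL$ by $\Fr^a$, for all $a\geq 0$.

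By the Skolem--Mahler--Lech theorem, the Zariski closure of these points contains a connected component of the algebraic group generated by $\lambda$. So $\mathcal Z$ contains a dense open subset of that component, and hence a torsion point.
\end{proof}

Fix such an $\cL$, and choose $\ell$ and $\C\cong\Ql$ afresh for it. The surface $\overline U$ is rational, hence simply connected. So $\Gamma_U=\pi_1(U)$ is generated by local monodromy elements, and $\det\cL$ has finite order.

For all $a$ divisible by a suitable integer, the conjugate of $\cL$ by $\Fr^a$ has the same local eigenvalues as $\cL$. It also has Mellin trace $f$. By Lemma \ref{lem:faithful}(i), these conjugates are finite in number. Hence some power $\Fr^t$ fixes $\cL$.

Let $W\subseteq H^1(U,\End\cL)$ be as in (W2). Cohomological rigidity means that $W=0$. A class $\xi\in W$ gives a deformation $\widetilde\cL$ with undeformed local monodromy. Write
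\[
m_{\widetilde\cL}=f+\epsilon\,\delta(\xi).
\]
For generic $\tau$, the left side is the trace of a representation on a free $\C[\epsilon]/\epsilon^2$-module of rank $N$. So it is a pseudocharacter, and it is residually trivial at $\tau=1$. By (P2), $\delta(\xi)$ is a formal family. The map $\delta$ is linear, and it commutes with $\Fr^t$ by \eqref{eqn:equivariance} applied to $\widetilde\cL$.

The eigenvalues of $\Fr^t$ on $W$ have absolute value $Q^{t/2}$, by (W2). Its eigenvalues on formal families are integral powers of $Q^t$, by \eqref{eqn:tate}. Therefore $\delta=0$. But $\delta$ is injective, by Lemma \ref{lem:faithful}(ii). So $W=0$, which proves Theorem \ref{thm:rigid}. \qed

\subsection{Integrality and Hodge structures}\label{ssec:hodge}
We use two theorems about an irreducible cohomologically rigid local system with finite determinant and quasi-unipotent monodromy at infinity.
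\begin{itemize}
\item It is defined over the integers of a number field \cite[Theorem 1.1]{EG18}.
\item It underlies a polarizable complex variation of Hodge structure \cite[Lemma 4.5]{Sim92}, \cite[\S10.1]{Moc06}. The reason is that rescaling the Higgs field is a continuous deformation which preserves the local monodromy.
\end{itemize}
The hypotheses are stable under Galois conjugation of the coefficients. By Simpson's argument \cite[Theorem 5]{Sim92}, $\cL$ is then a direct summand of a polarizable integral variation of Hodge structure.

\begin{proof}[Proof of Theorem \ref{thm:structure}(i), (ii)]
Let $s\in\Q$, so that $L_\tau$ has finite monodromy. By Saito's theory \cite{Sai90}, each $R^i(\mathrm{pr}_X)_*(j_*\cL\otimes L_\tau)$ is a direct summand of a graded-polarizable variation of mixed Hodge structure with an integral lattice. Its irreducible constituents, and their Galois conjugates, are therefore integral and underlie polarizable complex variations. The identity $m_\cL=f$ holds for every $\tau$. So each constituent of $\rho_s$ occurs among them. This proves (ii), and (i) follows as in Lemma \ref{lem:reduction}.
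\end{proof}

\section{Frobenius structures and algebraic solutions}\label{sec:frobenius}
In this section we pass from Galois invariance to a Frobenius structure on the pencil itself, and then prove Theorem \ref{thm:GK}.

By Theorem \ref{thm:structure}(i) and (P1), the coefficients of all the $f(\gamma)$ lie in one number field. Enlarge $K$ so that it is Galois over $\Q$ and contains these coefficients and the entries of the $B_i$.

\subsection{The trace is motivic}\label{ssec:motivic}
The completed group algebra of $\Gamma$ is the Betti realization of a pro-object of the category of mixed Tate motives over a ring of $S$-integers of $K$ \cite[Theorem 4.4]{DG05}. Likewise $\Q[\![u]\!]$ is the Betti realization of $\prod_{n\geq 0}\Q(n)$. The $\ell$-adic image of $G_K$ is Zariski dense in the Tannakian group of this category. This is because the $\ell$-adic regulators are injective, by Soul\'e's theorem \cite{Sou81} and Kummer theory.

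Theorem \ref{thm:invariant} thus says that $f$ is invariant under the Tannakian group. In other words, it is a morphism of motives with coefficients in a number field. The group is defined over $\Q$, so the same holds for every conjugate $f^\sigma$.

The de Rham realization of the completed group algebra is the completed free algebra on letters dual to the forms $dx/(x-x_i)$. A word $w$ of length $n$ lies in the step $F^{-n}$ of the Hodge filtration and in $J^n$. Its image under $f^\sigma$ therefore lies in $F^{-n}$ and in $W_{-2n}$, so it is a multiple of $s^n$. The coefficient can be read off on the graded pieces for the weight filtration. By \eqref{eqn:leading}, the de Rham realization of $f^\sigma$ is
\begin{equation}\label{eqn:deRham}
w\longmapsto s^{|w|}\tr w(B_1^\sigma,\dots,B_r^\sigma).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:structure}(iii)]
The period isomorphism sends $\gamma$ to its series of iterated integrals, and $u$ to $2\pi is$. Substituting this series in \eqref{eqn:deRham} gives the trace of the monodromy of $\nabla^\sigma(s)$ along $\gamma$. This trace is therefore $f^\sigma(\gamma)$.
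\end{proof}

\subsection{The Frobenius structure}
Let $\fp$ be an unramified prime of $K$ of good reduction, above a large prime $p$. Let $\varphi\in\Gal(K/\Q)$ be its arithmetic Frobenius. For logarithmic connections on $\PP^1$ over $\cO_{K_\fp}$, write $F^*$ for pullback by the absolute Frobenius. It is defined by local lifts of Frobenius, which are glued by Taylor series. The series converge because $p>2$.

\begin{prop}\label{prop:frobenius}
For every $\sigma\in\Gal(K/\Q)$ and every $s\in\Z_{(p)}$, there is an isomorphism $F^*\nabla^\sigma(s)\cong\nabla^{\varphi\sigma}(ps)$ over $K_\fp$.
\end{prop}

\begin{proof}
Treat $s$ as a variable over the $p$-adic completion $R$ of $\cO_{K_\fp}[s]$, fixed by Frobenius. The bundle underlying $F^*\nabla^\sigma(s)$ is trivial modulo $p$. It is therefore trivial, because $H^1(\PP^1,\cO)=0$. So
\[
F^*\nabla^\sigma(s)=d-\sum_iC_i(s)\frac{dx}{x-x_i},\qquad C_i(s)\in\mathrm{Mat}_N(R).
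\]
Modulo any power of $s$ these connections are unipotent. On unipotent connections, $F^*$ defines the crystalline Frobenius of the de Rham fundamental group \cite[\S11]{Del89}.

Being motivic, $f^\sigma$ is Galois equivariant on $p$-adic \'etale realizations. The $p$-adic unipotent fundamental group is crystalline, and its filtered Frobenius module is the de Rham fundamental group \cite{Ols11}. So $f^\sigma$ induces a morphism of filtered Frobenius modules. By the filtration argument above, this morphism is \eqref{eqn:deRham}. Its compatibility with Frobenius reads
\[
\tr w(C_1(s),\dots,C_r(s))=(ps)^{|w|}\tr w(B_1^{\varphi\sigma},\dots,B_r^{\varphi\sigma})
\]
for all words $w$. This holds as an identity of formal series in $s$, and hence in $R$. Now specialize $s$. The case $s=0$ is trivial. For $s\ne0$ the tuple on the right is absolutely irreducible, so the two tuples are conjugate.
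\end{proof}

\subsection{Proof of Theorem \ref{thm:GK}}\label{ssec:GK}
Suppose that $\nabla(s_0)$, with $s_0\in\Q$, has vanishing $p$-curvature for almost all primes. Put $\tau_0=e^{2\pi is_0}$, and enlarge $K$ to contain it. Fix $\sigma\in\Gal(K/\Q)$, and choose $s_1\in\Q$ with $e^{2\pi is_1}=\sigma(\tau_0)$.

Let $H_0$ and $H$ be the semisimplifications of $\nabla(s_0)$ and $\nabla^\sigma(s_1)$. By Theorem \ref{thm:structure}(iii), the monodromy of $H$ is the $\sigma$-conjugate of that of $H_0$. We will show that it is unitary.

By \cite[Theorem 13.0]{Kat70}, $H_0$ has finite local monodromy, and hence so does $H$. Choose a smooth projective curve $Y$, finite over $\PP^1$ and \'etale over $X$, on which both connections extend without poles. Call the extensions $H_0$ and $H$ again. Enlarge $K$ so that $Y$ and all irreducible constituents are defined over it, and extend $\sigma$.

\emph{Step 1: Frobenius carries $H$ to $H_0$.} By Chebotarev's theorem there are arbitrarily large primes $\fp$ with $\varphi=\sigma^{-1}$. For these, $\sigma(\tau_0)^p=\tau_0$, so $ps_1\equiv s_0\bmod\Z$. Proposition \ref{prop:frobenius} gives $F^*\nabla^\sigma(s_1)\cong\nabla(ps_1)$. By periodicity, the latter has semisimplification $H_0$.

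The functor $F^*$ is exact, commutes with pullback to $Y$, and takes modifications along the boundary to such modifications. Hence $F^*H$ and $H_0$ have the same composition factors as connections on $Y$ over $K_\fp$.

\emph{Step 2: descent.} Spread out $H_0$, and let $\mathcal H_0$ be the resulting lattice at $\fp$. Its $p$-curvature vanishes modulo $p$. So for a local coordinate with vector field $\partial$, the operator $\partial^p/p!$ preserves $\mathcal H_0$. Together with $\partial$, this operator generates Berthelot's ring $\cD^{(1)}$ of differential operators of level one.

Berthelot's Frobenius descent \cite[2.3.6, 4.1.3]{Ber00} states that $F^*$ is an equivalence from $\widehat\cD^{(0)}$-modules to $\widehat\cD^{(1)}$-modules. Therefore $\mathcal H_0\cong F^*\mathcal H_1$ for a vector bundle with connection $\mathcal H_1$. By the same equivalence and Step 1, $\mathcal H_1[1/p]$ and $H$ have the same composition factors.

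\emph{Step 3: semistability.} A subbundle of positive degree in the special fiber of $\mathcal H_1$ would pull back to a subbundle of degree at least $p$ in the special fiber of $\mathcal H_0$. But these special fibers are reductions of one fixed bundle, so the degrees of their subbundles are bounded independently of $p$. For large $p$, the special fiber of $\mathcal H_1$ is therefore semistable of degree zero, and so is its generic fiber. The composition factors of the connection have degree zero, so they are semistable as bundles. Thus the bundle underlying $H$ is semistable.

\emph{Step 4: unitarity.} By Theorem \ref{thm:structure}(ii), each irreducible constituent of $H$ underlies a polarizable complex variation of Hodge structure on $Y$. By Griffiths' curvature formula, the smallest nonzero step of its Hodge filtration has nonnegative degree, and degree zero only if it is flat. By semistability it is flat, so by irreducibility it is everything. Hence the polarization is definite, and $H$ is unitary.

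Since $\sigma$ was arbitrary, the monodromy of $H_0$ is integral, and it is bounded at every archimedean place. It is therefore finite. By Lemma \ref{lem:reduction}, this proves Theorem \ref{thm:GK}. \qed

\section{Relationship to equivariant quantum connections}\label{sec:quantum}
We return to the setting of \cite{Lee23a}. Let $Z$ be a conical symplectic resolution, with an action of a torus $\mathsf T$ containing the contracting circle. Its quantum connection $t\partial_a-a\,\ast$ acts on the free module $H^*_{\mathsf T}(Z)$. Setting $t=1$, we obtain a connection $\nabla^Z(\mu)$ in the K\"ahler variables $q$ for each $\mu\in\operatorname{Lie}\mathsf T$. The shift operators intertwine $\nabla^Z(\mu)$ with its translates by cocharacters \cite{BMO11, MO19}.

\begin{assm}\label{assm:rational}
The connection form of $\nabla^Z(\mu)$ is a finite sum of terms $B_k(\mu)\,d\log g_k(q)$, with rational functions $g_k$ and matrices $B_k(\mu)$ defined over $\Qb$. The shift operators are rational functions of $q$.
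\end{assm}

The first condition is part of the expected form of quantum multiplication on a symplectic resolution. It is proved for Springer resolutions in \cite{BMO11} and for Nakajima varieties in \cite{MO19}. The second is used only to know that the monodromy traces are periodic in $\mu$. For Springer resolutions this can be read off from the Hecke algebra description in \cite{BMO11}.

\begin{cor}\label{cor:quantum}
Under Assumption \ref{assm:rational}, let $\mu\in\operatorname{Lie}\mathsf T$ be rational. Then every irreducible constituent of the monodromy of $\nabla^Z(\mu)$ is integral and underlies a polarizable complex variation of Hodge structure. If $\nabla^Z(\mu)$ has a full set of flat sections modulo almost all primes, then all its flat sections are algebraic functions of $q$.
\end{cor}

\begin{proof}
Write $\mu=s_0\beta$, with $s_0\in\Q^\times$ and $\beta$ a cocharacter, and restrict to the line $s\beta$. The monodromy traces are entire in the equivariant parameters. They are periodic where the shift operators are invertible, and hence everywhere.

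Choose a homogeneous basis $v_i$ of $H^*_{\mathsf T}(Z)$, of degrees $2d_i$. Since $c_1(Z)=0$, the variables $q$ have degree zero. So for a divisor class $a$, the coefficient of $v_i$ in $a\ast v_j$ is $s^{1+d_j-d_i}$ times a function of $q$. In the basis $s^{-d_i}v_i$ the connection is therefore a periodic pencil. Now apply Theorems \ref{thm:GK} and \ref{thm:structure}.
\end{proof}

\begin{rem}
For \eqref{eqn:TP1}, the loops around $0$, $1$ and $\infty$ have traces $2$, $1+\tau^2$ and $2\tau^{-1}$, where $\tau=e^{2\pi i\mu}$. The residue at $0$ is a nonzero nilpotent for $\mu\neq0$. So the monodromy is infinite, in agreement with the fact that the flat sections modulo $p$ found in \cite{Lee23a} have rank one. Where Lee's conjecture holds, Corollary \ref{cor:quantum} has an enumerative reading. If the quantum Steenrod operations of all divisors vanish at $\mu$ for almost all $p$, then the quantum differential equation at $\mu$ has algebraic solutions.
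\end{rem}

\end{document}
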